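# Linear bounds in the Eisenbud–Harris conjecture and in Freiman's 3k−4 conjecture modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisenbud and Harris proved in 1982 that a curve of high genus in $\mathbb P^r$ lies on a surface of small degree, provided the degree of the curve is exponentially large in $r$. They conjectured that a linear bound suffices. We prove this with the bound $36r$. We also prove Freiman's $3k-4$ theorem in $\mathbb Z/p\mathbb Z$ for all sets of size at most $p/14$; the previous bound was $p/10^{215}$. Both results follow from one theorem on spaces of functions with small square.

## 1. Results

### Curves of high genus

For $1\le\alpha\le r-2$, put $s=r-1+\alpha$ and write $d-1=ms+\varepsilon$ with $0\le\varepsilon<s$. Define
$$\mu=\max\Big(0,\Big\lfloor\frac{\alpha-r+2+\varepsilon}{2}\Big\rfloor\Big),\qquad \pi_\alpha(d,r)=\binom m2s+m(\varepsilon+\alpha)+\mu .$$

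**Theorem A.** *Let $C\subset\mathbb P^r_{\mathbb C}$ be an integral nondegenerate curve of degree $d\ge36r$, and let $1\le\alpha\le r-2$. If $p_a(C)>\pi_\alpha(d,r)$, then $C$ lies on a surface of degree at most $r+\alpha-2$.*

Eisenbud and Harris [EH, Theorem 3.22] proved this conclusion for $d\ge d_0(r)$, where $d_0(r)=2^{r+1}$ for $r\ge8$. They conjectured it for $d\ge2r+2\alpha-1$ (see [Pe, Conjecture 2.9]). The conjecture is known for $\alpha=1$ [EH] and for $\alpha=2$, $r\ge8$ [Pe]. I know of no earlier subexponential bound valid for all $\alpha\le r-2$.

### Small sumsets modulo a prime

**Theorem B.** *Let $p$ be prime and let $\mathcal A\subset\mathbb Z/p\mathbb Z$ have $k$ elements. Suppose that $|\mathcal A+\mathcal A|=2k-1+g$, where $0\le g\le k-3$, and that $p\ge5k+9g$. Then $\mathcal A$ lies in an arithmetic progression with at most $k+g$ terms.*

*In particular, the conclusion holds whenever $|\mathcal A+\mathcal A|\le3k-4$ and $k\le p/14$.*

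This improves each of the following results.

| Source | Doubling constant | Size condition |
|---|---|---|
| Rødseth [Rø], after Freiman | $2.4$ | $k\le p/10.7$ |
| Lev–Shkredov [LSh] | $2.59$ | $k<0.0045p$ |
| Lev–Serra [LSe] | $2.7652$ | $k<1.25\cdot10^{-6}p$ |
| Green–Ruzsa [GR] | $3$ | $k<p/10^{215}$ |

At doubling $2.4$, Theorem B needs only $k\le p/8.6$. The conjectured condition is $p\ge2k+2g+1$, apart from a boundary case [Gr].

### Points imposing few conditions on quadrics

A finite set of $n$ points is in *symmetric position* if it is a Galois orbit with Galois group $S_n$. A generic hyperplane section of an integral curve in characteristic zero is an example.

**Theorem C.** *In characteristic zero, let $\Gamma$ be $n$ points in symmetric position spanning $\mathbb P^{a-1}$. Suppose that $\Gamma$ imposes $2a-1+g$ conditions on quadrics, where $0\le g\le a-3$, and that $n\ge5a+9g$. Then $\Gamma$ lies on an integral curve of degree at most $a-1+g$.*

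Here too the conjectured condition is $n\ge2a+2g+1$, apart from a boundary case [Ra, Conjecture 1.2]. Castelnuovo treated $g=0$, Fano and Eisenbud–Harris treated $g=1$, and Petrakiev [Pe] treated $g=2,3$. Rathmann [Ra] proved an infinitesimal version.

**What is not proved.** The bounds above have the conjectured order of magnitude, but not the conjectured constants. The sharp conjectures remain open. Theorem B also does not replace the results of [CGG] and [Gr] for denser sets with doubling close to $2$.

### Method

The plan comes from Scully's work on quasilinear quadratic forms [Sc, Lemmas 3.8 and 5.3]. Such forms correspond to subspaces of a field, and their tensor products correspond to product spaces. Scully adjoins a generic element of one factor and takes the largest subspace that it multiplies into the product. This gives a smaller problem over the function field of a hypersurface, to which induction applies.

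We do this with three elements, generic on the locus where they fail to generate the product space. The resulting subspace again has small square (Proposition 4). We then differentiate the curve supplied by induction to return to the original space (Proposition 5). No theorem on quadratic forms is used.

The relation between small sumsets, product spaces and curves is developed in [BSZ] and [CZ]. The differentiation arguments are related to Flanders's lemma [Fl] and to the lifting method of [CCD]. Section 5 uses an argument of Petridis [Pt].

## 2. The main theorem

Let $K$ be algebraically closed of characteristic zero, and let $\Gamma$ be a set of $n$ elements. For subspaces $A,B$ of the algebra $K^\Gamma$, write $AB$ for the span of their products.

A *symmetry* of $A$ is a map $x\mapsto\tau\circ x\circ\pi^{-1}$ preserving $A$, where $\tau\in\operatorname{Aut}K$ and $\pi$ permutes $\Gamma$. Call $A$ *admissible* if:

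1. evaluation embeds $\Gamma$ in $\mathbb P(A^*)$;
2. every nonzero element of $A$ has fewer than $n/2$ zeros;
3. the permutations induced by symmetries include a transitive group $G$ with no proper subgroup of index less than $n$.

In (3) one can take a cyclic group of prime order $n$, or the alternating group if $n\ge5$. Let $\widetilde G$ be the group of symmetries lying over $G$. We use (3) in the following form.

$(*)$ *If $\widetilde G$ acts on a set with fewer than $n$ elements, every stabilizer maps onto $G$.*

Let $Z(A)\subset\mathbb P(A^*)$ be the scheme defined by all quadrics through $\Gamma$. Symmetries act on $\mathbb P(A^*)$ by collineations preserving $Z(A)$.

**Theorem 1.** *Let $A$ be admissible of dimension $a$. Suppose that*
$$\dim A^2\le2a-1+g,\qquad0\le g\le a-3,\qquad n\ge5a+9g.$$
*Then $\Gamma$ lies on an integral curve of degree at most $\dim A^2-a$ which is an irreducible component of $Z(A)$.*

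Theorem C is a special case, since points in symmetric position are in linearly general position.

We need the following classical facts ([ACGH, Chapter III], [EH, Chapter 3]). Let $Y\subset\mathbb P^{a-1}$ be integral and nondegenerate, with Hilbert function $h_Y$. If $Y$ is a curve of degree $e$, then
$$h_Y(j)-h_Y(j-1)\ge\min\big(e,\ j(a-2)+1\big),\tag{1}$$
$$p_a(Y)\le\sum_{j\ge1}\max\big(0,\ e-j(a-2)-1\big).\tag{2}$$
If $\dim Y\ge2$, taking hyperplane sections gives $h_Y(2)\ge3a-3$.

**Lemma 2.** *Suppose $\dim A^2\le3a-4$. Let $Y\subset Z(A)$ be an integral nondegenerate variety over an algebraically closed extension of $K$. Then $Y$ is a curve and a component of $Z(A)$, so it is defined over $K$. Moreover,*
$$\deg Y\le\dim A^2-a,\qquad p_a(Y)\le\dim A^2-2a+1.$$

*Proof.* A component $Y'$ containing $Y$ has $h_{Y'}(2)\le\dim A^2\le3a-4$. So it is a curve and equals $Y$. Now apply (1) with $j=2$, and then (2). ∎

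## 3. Proof of Theorem 1

We induct on $a$, over all fields $K$ simultaneously.

If $a=3$, then $\Gamma$ lies on a conic, which is integral by condition (2) of admissibility. It is the only conic through $\Gamma$, since $n>4$.

Assume from now on that $a\ge4$. Put $\kappa=\dim A^2-a\le a-1+g$, and consider the closed set
$$\Delta=\{(l_0,l_1,l_2)\in A^{\oplus3}:\ l_0A+l_1A+l_2A\ne A^2\}.$$

### 3.1. The case where Δ is small

**Proposition 3.** *If $\Delta$ has codimension at least $2$, the conclusion of Theorem 1 holds.*

*Proof.* Let $S=\operatorname{Sym}A$, let $I$ be the ideal generated by the quadrics through $\Gamma$, and put $R=S/I$. Thus $R_1=A$, $R_2=A^2$ and $Z(A)=\operatorname{Proj}R$.

Choose general $l_0,l_1\in A$, and write $\bar S=S/(l_0,l_1)$ and $\bar R=R/(l_0,l_1)$. By hypothesis, $x\bar R_1=\bar R_2$ for all $x\in A$ outside a set of codimension at least $2$.

*Step 1: $\bar R_3=0$.* Put $J=\{y\in\bar R_1:y\bar R_2=0\}$, and choose $x$ with $x\bar R_1=\bar R_2$. If $y\in\bar R_1$ and $xy\in J\bar R_1$, then
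$$y\bar R_2=xy\bar R_1\subset J\bar R_2=0.$$
So multiplication by $x$ is an isomorphism $\bar R_1/J\to\bar R_2/J\bar R_1$.

If these spaces were nonzero, the determinant of this map would be a nonconstant form in $x\in A$. On its zero hypersurface we would have $x\bar R_1\ne\bar R_2$, a contradiction. Hence $J=\bar R_1$ and $\bar R_3=0$.

It follows that $l_1:(R/l_0R)_j\to(R/l_0R)_{j+1}$ is onto for $j\ge2$. Since $\dim(R/l_0R)_2=\kappa$, we get
$$\dim R_j\le a+(j-1)\kappa\qquad(j\ge1).\tag{3}$$
Thus $Z(A)$ has dimension at most $1$, and at most $\kappa$ one-dimensional components.

*Step 2: $Z(A)$ has at most $\dim R_5$ isolated points.* Put $P=K[l_0,l_1]$ and
$$T=\operatorname{Tor}_1^P(R,K)=\operatorname{Tor}_1^S(R,\bar S)=\ker(I\otimes_S\bar S\to\bar S).$$
This is an $\bar R$-module. It is a quotient of $\ker(I_2\otimes_K\bar S\to\bar S)$, because $I$ is generated by $I_2$.

That kernel is generated in degree $2$ and in the degrees where $\operatorname{Tor}_2^{\bar S}(\bar R,K)\ne0$. By the Koszul complex and Step 1, these degrees are at most $4$. Using $\bar R_3=0$ again, we obtain $T_j=0$ for $j\ge7$.

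So in the minimal free resolution $F_\bullet$ of $R$ over $P$, the module $F_1$ is generated in degrees at most $6$. Let $\mathfrak m=(l_0,l_1)$. The local cohomology $H^1_{\mathfrak m}(R)$ is a subquotient of $H^2_{\mathfrak m}(F_1)$, and therefore vanishes in degrees at least $5$. The radical of $\mathfrak mR$ is the irrelevant ideal, so
$$R_5\longrightarrow H^0(Z(A),\mathcal O(5))$$
is onto. This proves Step 2.

By (3), $\dim R_5\le a+4\kappa<n$. So some point of $\Gamma$ lies on a one-dimensional component $Y$ of $Z(A)$. By $(*)$, the stabilizer of $Y$ is transitive on $\Gamma$. Thus $\Gamma\subset Y$, and Lemma 2 applies. ∎

### 3.2. Passing to a subspace over a function field

Suppose now that $\Delta$ has an irreducible component $\Delta_0$ of codimension $0$ or $1$. The set $\Delta$ is defined by minors of degree $\dim A^2<n$, so there are fewer than $n$ such components. By $(*)$, the stabilizer $\widetilde G_0$ of $\Delta_0$ maps onto $G$.

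Let $F$ be an algebraic closure of $K(\Delta_0)$, and let $l=(l_0,l_1,l_2)\in A_F^{\oplus3}$ be the generic point of $\Delta_0$. Define
$$M=l_0A_F+l_1A_F+l_2A_F,\qquad A'=\{y\in A_F:\ yA_F\subset M\},\qquad a'=\dim A'.$$

**Proposition 4.** *The space $A'\subset F^\Gamma$ is admissible, $3\le a'<a$, and*
$$\dim A'^2\le\dim A^2-3(a-a').$$
*Moreover, a triple in $A'$ that is generic over $F$ is a generic point of $\Delta_0$ over $K$.*

*Proof.* We have $l_i\in A'$, and $A'\ne A_F$ because $M\ne A_F^2$. Linearly dependent triples have codimension $a-2\ge2$ in $A^{\oplus3}$, so $a'\ge3$.

For distinct $P,Q\in\Gamma$, linear dependence of $l(P)$ and $l(Q)$ is a condition of codimension $2$. Hence $A'$ embeds $\Gamma$. The condition on zeros is inherited from $A$.

An element $\sigma=(\tau,\pi)$ of $\widetilde G_0$ defines an automorphism $\varphi\mapsto\tau\circ\varphi\circ\sigma^{-1}$ of $K(\Delta_0)$. Extend it to $F$. Together with $\pi$, it gives a symmetry of $A_F$ that fixes each $l_i$, and so preserves $A'$. Thus $A'$ is admissible.

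Let derivations act coordinatewise on $F^\Gamma$. The subspace
$$\mathcal T=\{\partial l:\ \partial\in\operatorname{Der}_KF\}\subset A_F^{\oplus3}$$
has dimension $\dim\Delta_0$, hence codimension at most $1$. Put
$$\mathcal B=\{b\in A_F^{\oplus3}:\ l\cdot b\in A'^2\},\qquad j=\dim A_F^2/M.$$
For $\partial\in\operatorname{Der}_KF$ we have $\partial(A'^2)\subset A'A_F\subset M$. So for $b\in\mathcal B$,
$$(\partial l)\cdot b=\partial(l\cdot b)-l\cdot\partial b\in M.$$
Sending $b$ to the map $\xi\mapsto\xi\cdot b$ therefore defines a linear map
$$\mathcal B\longrightarrow\operatorname{Hom}\big(A_F^{\oplus3}/\mathcal T,\ A_F^2/M\big).$$
Its kernel lies in $A'^{\oplus3}$, so $\dim\mathcal B\le3a'+j$. Since $A_F^{\oplus3}/\mathcal B\cong M/A'^2$,
$$\dim A^2-\dim A'^2=j+3a-\dim\mathcal B\ge3(a-a').$$

Finally, a generic triple $l'$ in $A'$ lies in $\Delta$, because $A'A_F\subset M$. It also specializes to $l$. Its Zariski closure over $K$ is therefore an irreducible subset of $\Delta$ containing $\Delta_0$, and so equals $\Delta_0$. ∎

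Put $g'=\max(0,\,g-(a-a'))$. Then
$$\dim A'^2\le2a'-1+g',\qquad0\le g'\le a'-3,\qquad n\ge5a'+9g'.$$
By induction, the image of $\Gamma$ lies on an integral curve $X\subset Z(A')$ over $F$. Let $e$ be its degree and $q$ its arithmetic genus. Lemma 2 gives $e\le a'-1+g'$ and $q\le g'$, so
$$n\ge5e+4q.\tag{4}$$

### 3.3. Lifting the curve

We first record how to differentiate on a curve. Let $\widetilde X$ be a smooth projective curve over an algebraically closed field $\Omega$ of characteristic zero, with canonical bundle $\mathcal K$. Let $\partial$ be a derivation of $\Omega$.

Any two extensions $D$ of $\partial$ to $\Omega(\widetilde X)$ differ by an $\Omega$-derivation. Given a point $Q$ with uniformizer $z$, the extension with $Dz=0$ acts coefficientwise on power series in $z$. So it preserves $\mathcal O_Q$ and satisfies
$$(D\varphi)(Q)=\partial(\varphi(Q))\qquad(\varphi\in\mathcal O_Q).\tag{5}$$

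Let $f$ be the local expression of a triple of sections of a line bundle $\mathcal L$. Then $\det(f,df,Df)$ does not depend on the extension $D$, and it is multiplied by $u^3$ when $f$ is replaced by $uf$. Choosing $D$ as above at each point shows that it is regular. Thus
$$\det(f,df,Df)\in H^0(\mathcal K\otimes\mathcal L^3).\tag{6}$$

**Proposition 5.** *$\Gamma$ lies on an integral curve in $Z(A)$.*

*Proof.* Let $l'$ be a generic triple in $A'$ over $F$, and work over an algebraic closure $\Omega$ of $F(l')$. Let $\widetilde X$ be the normalization of $X$, of genus $\gamma\le q$, and let $\mathcal L$ be the pullback of $\mathcal O(1)$.

Choose a point of $\widetilde X$ over each $P\in\Gamma$, and call it $P$ again. Trivialize the fibre of $\mathcal L$ there so that each section $y\in A'$ has its given value $y(P)$.

Let $f$ be the local expression of $l'$. It maps $\widetilde X$, without base points, onto a plane curve that is not a line. Consider the cross product
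$$W=f\times df\in H^0(\mathcal K\otimes\mathcal L^2)^{\oplus3}.$$
Its three components are linearly independent. Let $E_0$ be their common zero divisor. Since $l'$ is generic, $E_0=\sum(m_Q-1)Q$, where $m_Q$ is the multiplicity of the branch of $X$ at $Q$. A branch of multiplicity $m_Q$ contributes at least $m_Q-1$ to $q-\gamma$, so $\deg E_0\le q$.

*Step 1: extending elements of $A$ to rational sections.* By Proposition 4, the vectors $\partial l'$ with $\partial\in\operatorname{Der}_K\Omega$ form a subspace of codimension at most $1$ in $A_\Omega^{\oplus3}$. Write this subspace as
$$\{\xi:\ \theta_0(\xi_0)+\theta_1(\xi_1)+\theta_2(\xi_2)=0\},$$
where $\theta=(\theta_0,\theta_1,\theta_2):A_\Omega\to\Omega^3$ is linear and may be zero. For each such $\xi$, (5) and (6) give a section $\omega_\xi\in H^0(\mathcal K\otimes\mathcal L^3)$ with
$$\omega_\xi(P)=W(P)\cdot\xi(P)\qquad(P\in\Gamma).$$

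Given $x\in A_\Omega$, choose a nonzero $\eta\in\Omega^3$ with $\theta(x)\in\Omega\eta$, and a basis $v,v'$ of $\eta^\perp$. Then $\omega_{xv}$ and $\omega_{xv'}$ are defined. The section
$$\omega_{xv}\,(v'\cdot W)-\omega_{xv'}\,(v\cdot W)\in H^0(\mathcal K^2\otimes\mathcal L^5)$$
vanishes on $\Gamma$. The bundle has degree $5e+4\gamma-4<n$ by (4), so the section is zero. Hence
$$\tilde x=\frac{\omega_{xv}}{v\cdot W}=\frac{\omega_{xv'}}{v'\cdot W}$$
is a section of $\mathcal L(E_\eta)$, where $E_\eta$ is the common zero divisor of $v\cdot W$ and $v'\cdot W$. It satisfies $\tilde x(P)=x(P)$ for $P\in\Gamma\setminus E_\eta$.

*Step 2: bounding the poles.* Put $\varphi=\eta\cdot f$. The divisor $E_\eta$ is the zero divisor of the vector
$$\eta\times W=f\,d\varphi-\varphi\,df.$$
Away from the zeros of $\varphi$ it equals $E_0$. At a zero of $\varphi$ of order $t$ it has multiplicity $t-1$. So $\deg E_\eta\le e+q-1$. Also, $E_\eta=E_0$ unless $\eta$ lies on the dual of the plane curve.

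If $\theta$ has rank at most $1$, use the same $\eta$ for every $x$, and put $E=E_\eta$. If $\theta$ has rank at least $2$, then $\theta(x)$ is off the dual curve for general $x$, because the dual curve is irreducible and is not a line. In that case choose a basis of general elements and put $E=E_0$.

In either case, applying Step 1 to a basis gives a linear map
$$A_\Omega\to H^0(\mathcal L(E)),\qquad x\mapsto\tilde x,$$
with $\deg E\le e+q-1$ and $\tilde x=x$ on $\Gamma\setminus E$.

*Step 3: a curve in $Z(A)$.* By (4),
$$|\Gamma\setminus E|>n/2,\qquad|\Gamma\setminus E|\ge4e+3q+1>2\deg\mathcal L(E).$$
The first inequality and admissibility show that $x\mapsto\tilde x$ is injective. The second shows that the sections $\tilde x$ satisfy every quadratic relation of $A$, and that $\tilde y=y$ for $y\in A'$.

These sections therefore map $\widetilde X$ onto a nondegenerate integral curve $Y\subset Z(A)$. By Lemma 2, $Y$ is defined over $K$. Its projection by $l'$ is the plane curve $l'(X)$, which contains $l'(\Gamma)$.

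*Step 4: $\Gamma\subset Y$.* Suppose that $P\in\Gamma\setminus Y$. Let $\Sigma$ be the cone over $Y$ with vertex $P$, an integral surface defined over $K$.

The forms $l'_0,l'_1,l'_2$ have a common zero on $\Sigma$. Indeed, if they have none on $Y$, then $l'(P)=l'(y)$ in $\mathbb P^2$ for some $y\in Y$, and they have one on the line joining $P$ to $y$.

The triples with a common zero on $\Sigma$ form an irreducible hypersurface in $A^{\oplus3}$, given by the Chow form of $\Sigma$. This hypersurface determines $\Sigma$. It contains the generic point $l'$ of $\Delta_0$, so it equals $\Delta_0$. Hence $\widetilde G_0$ preserves $\Sigma$.

As $a\ge4$, the nondegenerate surface $\Sigma$ is not a plane, so its vertex is unique. Thus $\widetilde G_0$ fixes $P$, contradicting transitivity. ∎

Propositions 3 and 5, together with Lemma 2, prove Theorem 1.

## 4. Proof of Theorem B

Let $\Gamma$ be the group of $p$-th roots of unity in $\mathbb C$. Let $A$ be spanned by the functions $x_i(\zeta)=\zeta^i$ for $i\in\mathcal A$. Then $\dim A=k$ and $\dim A^2=|\mathcal A+\mathcal A|$.

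The space $A$ embeds $\Gamma$ and is preserved by rotations of $\Gamma$. By Chebotarev's theorem, all minors of the Fourier matrix of prime order are nonzero. So a nonzero element of $A$ has at most $k-1<p/2$ zeros, and $A$ is admissible. Theorem 1 gives a curve $Y\supset\Gamma$ of degree $e\le k-1+g$ which is a component of $Z(A)$.

The scheme $Z(A)$ is defined by the binomials $x_ix_j-x_{i'}x_{j'}$ with $i+j=i'+j'$. Its intersection with the torus of $\mathbb P^{k-1}$ is therefore a closed subgroup. The curve $Y$ contains the identity, which is the point $\zeta=1$. So $Y$ is the closure of the identity component, a one-dimensional subtorus.

Write this subtorus as $t\mapsto(t^{m_i})_{i\in\mathcal A}$, with integers $m_i\ge0$ having greatest common divisor $1$ and with $m_{i_0}=0$ for some $i_0$. Then $e=\max m_i$.

Let $\zeta$ be a primitive $p$-th root of unity. Since $\Gamma\subset Y$, there is $t$ with $t^{m_i}=\zeta^{i-i_0}$ for all $i\in\mathcal A$. The gcd condition gives $t^p=1$, so $t=\zeta^\delta$ for some $\delta$. Hence $i=i_0+\delta m_i$ for all $i\in\mathcal A$. So $\mathcal A$ lies in a progression with $e+1\le k+g$ terms.

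For the last assertion of the theorem, Cauchy–Davenport gives $g\ge0$, and $g\le k-3$ gives $5k+9g<14k$. ∎

## 5. Proof of Theorem A

Let $K$ be an algebraic closure of $\mathbb C(t_1,\dots,t_r)$, and let $H$ be the generic hyperplane $z_0=\sum t_iz_i$. Put $\Gamma=C\cap H$. Let $A\subset K^\Gamma$ consist of the linear forms on $H$, divided by $z_1$. Put $h(j)=\dim A^j$ and $c_j=d-h(j)$, so that $h(1)=r$.

We use the following standard facts ([EH, Chapter 3], [Pe, §2.1]). The set $\Gamma$ is in symmetric position. In particular, $A$ is admissible, and any $h(j)$ points of $\Gamma$ impose independent conditions on $A^j$. Also,
$$h(i+j)\ge\min\big(d,\ h(i)+h(j)-1\big),\qquad p_a(C)\le\sum_{j\ge1}c_j.\tag{7}$$

Put $u(j)=js-\alpha+1$. Then $u(1)=r$, $s\le2r-3$, and
$$\pi_\alpha(d,r)=\sum_{j=1}^m\big(d-u(j)\big)+\mu.$$

### Step 1: Γ lies on an integral curve X ⊂ H of degree e ≤ (8r−13)/3

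Suppose first that $h(2)\ge3r-3$ and $h(4)\ge4s+1+\alpha/3$. Then $h(2)\ge u(2)$, and (7) gives
$$h(3)\ge u(3)-\alpha,\qquad h(j+4)\ge\min\big(d,\ h(j)+4s+\alpha/3\big).$$
So $h(j)\ge\min(d,u(j))$, except possibly for $j=3,7,11$, where the shortfall is at most $\alpha$. For $j=4,8,12,16$ we have $h(j)\ge js+1=u(j)+\alpha$, since $16s+1\le d$.

Moreover, $d-u(m+1)\le\alpha$ and $u(m+2)\ge d$. Hence
$$p_a(C)\le\sum_{j\ge1}\max\big(0,d-u(j)\big)+3\alpha-4\alpha\le\pi_\alpha(d,r),$$
a contradiction. Two cases remain.

*Case 1: $h(2)\le3r-4$.* Theorem 1 applied to $A$ gives a curve of degree at most $2r-4$.

*Case 2: $h(2)\ge3r-3$ and $h(4)<4s+1+\alpha/3$.* Then
$$h(4)\le(25r-35)/3\le3h(2)-4.$$
The space $A^2$ is admissible, since its nonzero elements have fewer than $h(2)<d/2$ zeros. With $a=h(2)$ and $g=h(4)-2a+1$, we have $0\le g\le a-3$ and
$$5a+9g=9h(4)-13h(2)+9\le36r-57.$$
Theorem 1 gives a curve in $Z(A^2)$ through $\Gamma$, of degree at most $h(4)-h(2)\le(16r-26)/3$. The quadratic Veronese image of $H$ is cut out by quadrics, so it contains $Z(A^2)$. The curve is therefore the image of a curve $X\subset H$ of half that degree.

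In both cases $e\le3r-5$ and $d>13e$. Let $\widetilde X$ be the normalization of $X$, of genus $\gamma$, and let $\mathcal L$ be the pullback of $\mathcal O(1)$. By (2), $\gamma\le e-1$. Lift $\Gamma$ to $\widetilde X$ and trivialize $\mathcal L$ there as in §3.3.

### Step 2: a product estimate

**Lemma 6.** *Let $B\subset K^\Gamma$ have dimension $c$, where $1\le c\le r-1$ and $r-2+c\le e$. Suppose that every nonzero element of $B$ has support of size at least $r+9e+2$. Then $\dim AB\ge2c+r-2$.*

*Proof.* We may assume $\dim AB<3r$. Let $\mathcal R\subset B\otimes\mathcal L$ be the subsheaf generated by $\ker(B\otimes A\to AB)$. Put $\mathcal F=(B\otimes\mathcal L)/\mathcal R$, and let $\mathcal E$ be $\mathcal F$ modulo torsion. The evaluations $b\otimes y\mapsto b(P)y(P)$, for $P\in\Gamma$, factor through $\mathcal F$.

*Claim: $B\to H^0(\mathcal E\otimes\mathcal L^{-1})$ is injective.*

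Choose a nonspecial line bundle $\mathcal M$ of degree $e$, trivialized on $\Gamma$. Let $U\subset K^\Gamma$ be the image of $H^0(\mathcal L\otimes\mathcal M)$. This bundle has no base points, so $U$ is spanned by units of $K^\Gamma$. Also, $\dim AU\le3e+1$.

Since $\mathcal R$ is globally generated, $H^1(\mathcal R\otimes\mathcal M)=0$. Hence the image of $H^0(\mathcal F\otimes\mathcal M)$ in $K^\Gamma$ is $BU$.

Suppose that $b\ne0$ is in the kernel. Then the image of $b\otimes\mathcal L$ in $\mathcal F$ is a torsion sheaf, on which evaluation is nonzero at each point of $\operatorname{supp}b$. So $BU\supset K^{\operatorname{supp}b}$. A nonzero element of $A$ has at most $r-1$ zeros. Therefore
$$\dim A_1BU\ge9e+3\quad\text{for every nonzero subspace }A_1\subset A.\tag{8}$$

Following Petridis, choose a nonzero $A_1\subset A$ minimizing $\rho=\dim A_1B/\dim A_1$. Then $\rho<3$. The function $\psi(V)=\dim VB-\rho\dim V$ on subspaces of $K^\Gamma$ is submodular and invariant under multiplication by units. It is nonnegative on subspaces of $A_1$, and $\psi(A_1)=0$. So for any unit $y$,
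$$\psi(V+yA_1)\le\psi(V)+\psi(yA_1)-\psi(V\cap yA_1)\le\psi(V).$$
Letting $y$ run through a basis of $U$ consisting of units gives $\psi(A_1U)\le0$. Thus $\dim A_1BU<3(3e+1)$, contradicting (8). This proves the claim.

Now let $l\in A$ be general, with divisor $D$ on $\widetilde X$. It consists of $e$ distinct points, any $r-1$ of which impose independent conditions on $A$. Let $V$ be the image of $B\otimes A$ in $\mathcal E|_D$. This map factors through $AB/lB$, so it suffices to prove $\dim V\ge c+r-2$.

We may choose $r-1\ge c$ points of $D$ generally. By the claim, $B$ then injects into the sum of the fibres of $\mathcal E\otimes\mathcal L^{-1}$ over $D$. Choose a minimal set $Q_1,\dots,Q_k\in D$ with this injectivity property. By minimality, some $b\in B$, viewed as a section, vanishes at $Q_1,\dots,Q_{k-1}$ but not at $Q_k$.

The projection of $V$ to these $k$ fibres has rank at least $c$. Its kernel contains $by|_D$ for all $y\in A$ with $y(Q_k)=0$. If the section $b$ is nonzero at $r-1$ or more points of $D$, these vectors span a space of dimension at least $r-2$, and we are done.

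Otherwise, some $by|_D$ is nonzero at exactly one point of $D$. The variety of pairs $(l,Q)$ with $l(Q)=0$ is irreducible, and $l$ is general. So $V$ contains such a vector for every point of $D$. Then $\dim V\ge e\ge c+r-2$. ∎

### Step 3: e ≤ s−1

Suppose that $e\ge s$. We claim that whenever $j\ge1$ and $c_{j+1}>0$,
$$c_j-c_{j+1}\ge\min(s,\ r-2+c_{j+1}).\tag{9}$$

If $(j+1)e<d$, Bézout's theorem gives $h=h_X$ in degrees up to $j+1$. Then (1) gives $c_j-c_{j+1}\ge\min(e,2r-3)\ge s$.

Otherwise put $i=\lceil d/e\rceil-1\le j$. By Bézout's theorem, (1) and $e\le3r-5$,
$$h(j+1)\ge h(i)=h_X(i)\ge r+(i-2)e\ge r+d-3e>r+10e.$$
Let $B_0=(A^{j+1})^\perp$ for the standard dot product on $K^\Gamma$. It has dimension $c_{j+1}$, and its nonzero elements have support of size greater than $h(j+1)$. Moreover, $AB_0\subset(A^j)^\perp$.

Put $c=\min(c_{j+1},\alpha+1)$. Choose $c_{j+1}-c$ points imposing independent conditions on $B_0$, and let $B\subset B_0$ be the subspace vanishing there. The space $AB_0$ takes arbitrary values at these points, while $AB$ vanishes at them. So Lemma 6 gives
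$$c_j\ge\dim AB_0\ge\dim AB+c_{j+1}-c\ge c_{j+1}+c+r-2.$$
This proves (9).

It follows that $c_{j+1}\le\Phi(c_j)$ for the nondecreasing function
$$\Phi(x)=\max\big(0,\ x-s,\ \lfloor(x-r+2)/2\rfloor\big).$$
We have $\Phi(x)=x-s$ for $x\ge s+\alpha$, and $d-u(j)=(m-j)s+\varepsilon+\alpha$. Starting from $c_1=d-u(1)$, we get $c_j\le d-u(j)$ for $j\le m$.

Next, $c_{m+1}\le\Phi(\varepsilon+\alpha)=\mu$. Finally, $c_{m+2}\le\Phi(\mu)=0$, because $\mu\le\alpha\le r-2$. Now (7) gives $p_a(C)\le\pi_\alpha(d,r)$, a contradiction.

### Step 4: the surface

We now have $e\le s-1\le2r-4$, and so $\gamma\le r-3$ by (2). Let $\Sigma\subset\mathbb P^r_{\mathbb C}$ be the Zariski closure of $X$ over $\mathbb C$. It is irreducible. It contains $C$, because the points of $\Gamma$ are generic points of $C$. Its generic hyperplane section contains $X$, so $\dim\Sigma\ge2$.

Let $f=(f_0,\dots,f_r)$ be the local expression of $\widetilde X\to\mathbb P^r_K$. Extend $\partial_i=\partial/\partial t_i$ to derivations $D_i$ of $K(X)$, and put
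$$v_{ij}=f_jD_if-f_iD_jf\qquad(1\le i,j\le r).$$
By (6), each $3\times3$ minor of $(f,df,v_{ij})$ is a section of $\mathcal K\otimes\mathcal L^4$, independent of the chosen extensions.

At $P\in\Gamma$, choose the extensions as in (5). Since $C$ is defined over $\mathbb C$, each vector $\partial_i(f(P))$ lies in the tangent plane to the affine cone over $C$ at $f(P)$. Differentiating $f_0(P)=\sum t_if_i(P)$ shows that $v_{ij}(P)$ also satisfies the equation of $H$. As $H$ is transverse to $C$, the vector $v_{ij}(P)$ is a multiple of $f(P)$.

So the minors vanish on $\Gamma$. Since $4e+2\gamma-2<d$, they vanish identically. Hence every $D_if$ lies in the span of $f$, $df$ and $D_1f$.

The $\mathbb C$-derivations of $K(X)$ are spanned by the $D_i$ and one $K$-derivation. The ratios $f_i/f_1$ therefore generate a field of transcendence degree at most $2$ over $\mathbb C$. So $\Sigma$ is a surface.

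By Bertini's theorem, $\Sigma\cap H$ is integral, and so equals $X$. Hence $\deg\Sigma=e\le r+\alpha-2$. ∎
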